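\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}{Definition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\dist}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Unbounded Fluctuations of the Longest Common Subsequence\\ and of the Edit Distance of Random Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two independent words of $n$ i.i.d.\ letters from a finite alphabet. For every non-degenerate letter distribution, including the uniform one, we prove that the length of their longest common subsequence fluctuates by at least a fixed power of $n$. In particular its variance diverges, and the largest probability of a single value tends to zero. The same holds for the Levenshtein distance and its weighted versions. These results follow from a general theorem on one-dimensional systems with a monotone constraint: if the accumulated information has only logarithmic fluctuations, then the total charge has power-law fluctuations. Our exponent is small, and the linear growth of the variance conjectured by Waterman is not obtained.
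\end{abstract}

\section{Introduction}

An optimum can be much steadier than the data from which it is computed. Concentration inequalities limit its fluctuations from above, but it is often hard to show that they grow at all. A long-standing instance is the comparison of two random words. There the lower bounds on the variance have relied on some asymmetry between the letters, or between the words. We show here that none is needed for the fluctuations to grow like a power of the length. The two main examples are the following.

\medskip\noindent{\bf a) Longest common subsequences:}
Let $L(x,y)$ be the largest length of a word that can be obtained from both $x$ and $y$ by deleting letters. Let $L_n=L(X,Y)$, where $X$ and $Y$ are independent words of $n$ i.i.d.\ letters. Chv\'atal and Sankoff \cite{CS} proved that $\E L_n/n$ converges, and suggested that $\var L_n=o(n^{2/3})$. Steele \cite{St} proved that $\var L_n\le n$, and Waterman \cite{Wa} conjectured that the growth is in fact linear.

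Linear growth was established by Lember and Matzinger \cite{LM} for binary words in which one letter is very rare. Houdr\'e and Ma \cite{HM} treated larger alphabets with one dominant letter. Linear bounds are also known for variants of the problem, in which one word has an additional letter \cite{BM}, or is periodic \cite{BC}. A recent account is in \cite{DH}. For uniformly distributed letters, and in particular for two sequences of fair coin tosses, we know of no earlier proof that $\var L_n\to\infty$.

\medskip\noindent{\bf b) Edit distances:}
The Levenshtein distance is the least number of insertions, deletions and substitutions that turn one word into another. For random words it raises the same question, as do the alignment scores used in sequence comparison.

These quantities are passage times in a planar lattice whose weights are strongly dependent. For i.i.d.\ weights, divergence of the planar fluctuations is classical \cite{NP,PP}; see \cite{Ch,El} for later forms. Those proofs rest on the monotonicity of the passage time in the individual weights. Words offer no such monotonicity, since the change of a letter creates some matches and destroys others.

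\medskip
Our approach has a parallel in the work of Aizenman, Goldstein and Lebowitz \cite{AGL} on one-dimensional systems of charges, whose language we adopt. They showed that an accumulated charge with bounded fluctuations is the increment of a field whose level can be read off the configuration, and that this makes the system rigid. We consider a different accumulated quantity. Given $Y$ and the coarse shape of the optimal alignment, the blocks of $X$ form a one-dimensional system whose accumulated \emph{information} varies by only $O(\log n)$. This is a bounded amount per scale, so on most scales the corresponding field has a well-defined level.

A local change of the word then gives away its position: it leaves either a step in the level or an improbable pattern. When the position can be recovered, choosing it at random spreads the change over nearly disjoint sets of outcomes, and so makes it less costly. By repeating this over all scales we improve the alignment by a power of $n$, while increasing no probability by more than a constant factor.

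\section{Formulation and results}

\subsection{Edit distances and constrained systems of charges}

\begin{df}
Let $\mathcal A$ be an alphabet of $k\ge2$ letters, and let $c$ be a metric on $\mathcal A$ with $c\le2$. The \underline{edit distance} $\dist(x,y)$ is the least total cost of turning the word $x$ into the word $y$, when an insertion or a deletion costs $1$ and the substitution of $b$ for $a$ costs $c(a,b)$.
\end{df}

This is a metric on the set of finite words. By \cite{WF}, it is also the least cost of an \emph{alignment}. An alignment is an order-preserving pairing of some letters of $x$ with some letters of $y$, in which a pair $(a,b)$ costs $c(a,b)$ and each unpaired letter costs $1$. Consequently
\begin{gather}
\dist(xx',y)=\min_{y=y'y''}\big[\dist(x,y')+\dist(x',y'')\big], \label{split}\\
\big|\,|x|-|y|\,\big|\le\dist(x,y)\le|x|+|y|-2L(x,y). \label{sandwich}
\end{gather}
If $c=2$ off the diagonal, the last inequality is an equality. If $c=1$ off the diagonal, $\dist$ is the Levenshtein distance.

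Our general theorem concerns the following systems. Each site $i=1,\dots,m$ carries a finite partially ordered set $S_i$, a strictly positive probability measure $\nu_i$ on $S_i$, and a nondecreasing function $q_i:S_i\to\mathbb R$, the \emph{charge}. Give $\Omega=\prod_iS_i$ the product order $\preceq$ and the product measure $\nu$. Let $K\subset\Omega$ be nonempty and \emph{decreasing}, meaning that $\zeta\preceq\xi\in K$ implies $\zeta\in K$. Put
\[
\mu=\nu(\,\cdot\mid K),\qquad Q(\xi)=\sum_iq_i(\xi_i),\qquad
g_i(\xi)=\sum_{\eta\preceq\xi_i}\nu_i(\eta)\big[q_i(\xi_i)-q_i(\eta)\big].
\]
Thus $g_i$ measures the room for lowering the charge at site $i$.

Write $\xi_{\le t}=(\xi_1,\dots,\xi_t)$, and let $K_t=\{\xi_{\le t}:\xi\in K\}$. Marginals of $\mu$ and $\nu$ are denoted by the same letters. The \emph{information field} is
\begin{equation}\label{field}
\cE_t(\xi)=\log_2\frac{\mu(\xi_{\le t})\,\nu(K_t)}{\nu(\xi_{\le t})},
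\end{equation}
with the value $-\infty$ if $\xi_{\le t}\notin K_t$. Up to a non-random centering, it is the antiderivative of the local quantity $\log_2[\mu(\xi_t\mid\xi_{\le t-1})/\nu_t(\xi_t)]$. Its mean is the relative entropy of the marginal of $\mu$ with respect to $\nu(\,\cdot\mid K_t)$. Hence $\E_\mu\cE_t\ge0$.

\subsection{Results}

Throughout, $\kappa=10^{-9}$.

\begin{thm}\label{thm:words}
Let $X$ and $Y$ be independent words of $n$ i.i.d.\ letters, with a common letter distribution $p$ that is positive on $\mathcal A$. Let $F_n$ be either $L(X,Y)$ or $\dist(X,Y)$. Then, for all sufficiently large $n$,
\begin{equation}\label{main1}
\inf_{z\in\mathbb R}\E|F_n-z|\ \ge\ n^{\kappa},\qquad\text{and hence}\qquad\var F_n\ \ge\ n^{2\kappa}.
\end{equation}
Moreover, for each $\eps>0$ there is $\kappa_\eps>0$, depending only on $\eps$, such that for all sufficiently large $n$
\begin{equation}\label{main2}
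\sup_{z\in\mathbb R}\Prob\big(|F_n-z|\le n^{\kappa_\eps}\big)\ \le\ \eps .
\end{equation}
\end{thm}

In particular $\max_z\Prob(L_n=z)\to0$, and no centering makes $L_n$ tight along any subsequence. The theorem is deduced from the following one.

\begin{thm}\label{thm:charges}
Let $\eps,\delta\in(0,1]$. Consider a system of charges as above, and let $N=32^J\le m$. Suppose that:
\begin{enumerate}
\item[a.] $\E_\mu\max_{t\le N}\cE_t\le12J$.
\item[b.] $\max q_i-\min q_i\le1/\delta$ for all $i\le N$.
\item[c.] $\frac1N\sum_{i\le N}\mu(g_i<\delta)\le\eps/4$.
\end{enumerate}
There are $\beta=\beta(\eps)>0$ and $J_0=J_0(\eps,\delta)$ such that, if $J\ge J_0$, then for every $z\in\mathbb R$
\begin{equation}\label{charges}
\E_\mu|Q-z|\ge N^{2\kappa}\qquad\text{and}\qquad\mu\big(|Q-z|\le N^\beta\big)\le\eps .
\end{equation}
\end{thm}

\subsection{Remarks}

\noindent 1) Theorem~\ref{thm:words} settles the divergence of the variance. It does not decide between the predictions of \cite{CS} and \cite{Wa}. We have not optimized $\kappa$, and we do not expect the method to reach the true exponent.

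\smallskip\noindent 2) Condition \emph{a.} cannot be dropped. Take $m=N$, $S_i=\{0,1\}$, $\nu_i(1)=0.9$, $q_i(\xi_i)=\xi_i$ and $K=\{Q\le0.8m\}$. For large $m$, conditions \emph{b.} and \emph{c.} hold with $\eps=1$ and $\delta=0.1$. Nevertheless $\E_\mu|Q-0.8m|$ stays bounded.

\smallskip\noindent 3) Condition \emph{c.} has a concrete meaning for words. If $Y$ is more than $k+1$ times as long as $X$, then with overwhelming probability $X$ is a subsequence of $Y$. The alignment then cannot be improved, and the variance tends to zero.

\smallskip\noindent 4) The theorems of \cite{AGL} assume stationarity and tightness. Neither is available here, but the mechanism is similar. Condition \emph{a.} corresponds to tightness. The level of the field, which is fixed in \cite{AGL} by a median along the line, is fixed here by a maximum over a window.

\smallskip\noindent 5) Other ingredients also have precedents. Bounding fluctuations from below by comparing a measure with its image under a modification is the method of \cite{LM} and \cite{Ch}. Gaining entropy from the position of rare stretches is familiar from disordered polymers \cite{GT,JL}. The counting of skeletons in Lemma~\ref{lem:nested} follows Alexander \cite{Al}.

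\section{Derivation}

The argument has two independent parts. In Sections 3.a and 3.b we prove Theorem~\ref{thm:charges}, without reference to words. In Section 3.c we show that an optimal alignment is a system of charges to which that theorem applies.

\subsection{Locating a change from the level of the field}

A \emph{window} is an interval $W$ of sites, and its \emph{level} is
\[
V(W)=\max_{t\in W}\cE_t .
\]

\begin{df}
A \underline{move} in $W$ is a nonnegative matrix $T(\xi,\zeta)$, indexed by $\Omega$, with row sums at most one and with two further properties. It vanishes unless $\zeta\preceq\xi$ and the two configurations agree outside $W$. Its value does not depend on their common coordinates to the right of $W$. The \underline{load} of $T$ is the maximum of the function
\[
\Phi_T(\zeta)=\frac1{\nu(\zeta)}\sum_\xi\nu(\xi)\,T(\xi,\zeta).
\]
\end{df}

The function $\Phi_T$ is linear in $T$, and depends only on the coordinates up to the right end of $W$. We write $fT$ for the matrix $f(\xi)T(\xi,\zeta)$. It is a move in $W'\supset W$ whenever $0\le f\le1$ and $f$ depends only on the coordinates up to the right end of $W'$.

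Let $\bar T$ be the stochastic matrix obtained by placing the missing mass of each row on the diagonal. If $T$ has load at most $\Lambda$, then $\nu\bar T\le(1+\Lambda)\nu$. Since $K$ is decreasing, $\mu\bar T$ is supported in $K$, and therefore
\begin{equation}\label{dom}
\mu\bar T\le(1+\Lambda)\,\mu .
\end{equation}

Fix an integer $A\ge4$. The first lemma says that, where the levels on the two sides of $W$ agree, a typical configuration is unlikely to look like the result of a move in $W$.

\begin{lem}\label{lem:step}
Let $W_-,W,W_+$ be disjoint windows, in this order from left to right, and write $V_\pm=V(W_\pm)$. Let $T$ be a move in $W$, and let $T'=\one\{V_+\ge V_--A\}\,T$. Then
\[
\E_\mu\big[\Phi_{T'}\,\one\{V_+\le V_-+A\}\big]\le2^{2A}.
\]
\end{lem}

\begin{proof}
The left side is the sum of
\[
\mu(\zeta)\,\frac{\nu(\xi)}{\nu(\zeta)}\,T(\xi,\zeta)
\]
over the pairs with $V_+(\xi)\ge V_-(\xi)-A$ and $V_+(\zeta)\le V_-(\zeta)+A$. For a contributing pair, $V_-(\xi)=V_-(\zeta)$, and this number is finite.

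Let $\tau(\xi)$ be the first $t\in W_+$ with $\cE_t(\xi)\ge V_-(\xi)-A$. The event $\{\tau=t\}$ depends only on $\xi_{\le t}$. For a contributing pair with $\tau(\xi)=t$ we have $\cE_t(\zeta)\le\cE_t(\xi)+2A$. By \eqref{field}, this means that
\begin{equation}\label{ratio}
\mu(\zeta_{\le t})\,\frac{\nu(\xi_{\le t})}{\nu(\zeta_{\le t})}\le2^{2A}\mu(\xi_{\le t}).
\end{equation}
Split the sum according to $t$, and retain only the restrictions $\tau(\xi)=t$ and \eqref{ratio}. Every factor other than $\mu(\zeta)$ then depends only on the first $t$ coordinates. Summing over the remaining ones and using \eqref{ratio}, we obtain the upper bound
\[
2^{2A}\sum_{t}\ \sum_{\xi_{\le t}:\,\tau=t}\mu(\xi_{\le t})\sum_{\zeta_{\le t}}T(\xi,\zeta)\ \le\ 2^{2A}\sum_t\mu(\tau=t)\ \le\ 2^{2A}. \qedhere
\]
\end{proof}

The second lemma converts this into a reduction of the load.

\begin{lem}\label{lem:half}
Let $W$ be divided into consecutive windows $W_1,\dots,W_{32}$. For each $i$ let $T_i$ be a move in $W_i$ with load at most $\Lambda'$, where $\Lambda'\ge2^{3A+3}$. Then there is an event $R$, determined by the coordinates up to the right end of $W$, such that
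\begin{equation}\label{irregular}
\mu(R^c)\le\frac1A\Big(32+\sum_{i=1}^{32}\E_\mu\big[V(W)-V(W_i)\big]\Big),
\end{equation}
and such that the move $\big(\one_R+\frac14\one_{R^c}\big)\,\frac1{32}\sum_iT_i$ has load at most $\Lambda'/2$.
\end{lem}

\begin{proof}
Write $V_i=V(W_i)$. For $2\le i\le31$, let $\Phi_i$ be the load function of $\one\{V_{i+1}\ge V_{i-1}-A\}\,T_i$. It depends only on the coordinates up to the right end of $W_{i+1}$. Define
\[
R_0=\{V_i\ge V_j-A\text{ for all }i,j\},\qquad R=R_0\cap\{\Phi_i\le2^{3A}\text{ for }2\le i\le31\}.
\]
For a configuration in $K\setminus R_0$, one of the nonnegative numbers $V(W)-V_i$ exceeds $A$. Also, by Lemma~\ref{lem:step}, $\mu(R_0\cap\{\Phi_i>2^{3A}\})\le2^{-A}\le1/A$. Markov's inequality now gives \eqref{irregular}.

Let $\Psi_i$ be the load function of $\one_RT_i$. Then $\Psi_i\le\Lambda'$ for all $i$, and $\Psi_i\le\Phi_i$ for $2\le i\le31$. Fix $\zeta$, and let $j$ be the first index with $\Phi_j(\zeta)>2^{3A}$. If there is no such index, put $j=32$.

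Suppose that $i\ge j+2$ and $T_i(\xi,\zeta)>0$. Then $\xi$ agrees with $\zeta$ up to the right end of $W_{j+1}$. Hence $\Phi_j(\xi)>2^{3A}$ and $\xi\notin R$. It follows that $\Psi_i(\zeta)=0$ for $i\ge j+2$. For $2\le i<j$ we have $\Psi_i(\zeta)\le2^{3A}$. At most three indices remain, namely $1$, $j$ and $j+1$. The load of the move in the statement is therefore at most
\[
2^{3A}+\frac{3\Lambda'}{32}+\frac{\Lambda'}4\ \le\ \frac{\Lambda'}2. \qedhere
\]
\end{proof}

We call $W$ \emph{regular} for $\xi$ if $\xi\in R$, and \emph{irregular} otherwise.

\subsection{Large changes with bounded load}

A window of \emph{rank} $j$ is an interval $(a32^j,(a+1)32^j]\subset[1,N]$, with $a$ an integer. Let $v_j$ be the average of $\E_\mu V(W)$ over the windows of rank $j$. Condition \emph{a.} and the inequality $\E_\mu\cE_t\ge0$ give
\begin{equation}\label{budget}
0\le v_0\le v_1\le\dots\le v_J\le12J .
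\end{equation}
Set
\[
H=256A,\qquad\Lambda=2^{H+3A+3}.
\]
Starting from a rank $j_0$, we construct moves of load at most $\Lambda$ in all windows of the ranks $j_0+s(H+1)$, $s=0,1,\dots$. These windows are called \emph{cells}, and the passage from $s-1$ to $s$ is called \emph{round} $s$.

\medskip\noindent{\bf The initial moves.}
The single-site move at $t$ replaces $\xi_t$ by $\eta$ with probability $\nu_t(\eta)$, for each $\eta\preceq\xi_t$. Its load is at most one, and it lowers $Q$ by $g_t$ on average. In a cell of rank $j_0$ we take the average of the single-site moves at its sites.

\medskip\noindent{\bf One round.}
Suppose that each cell $C$ of rank $j$ has a move $T_C$ with load at most $\Lambda$. A cell $W$ of rank $j+H+1$ consists of $32$ windows $G_1,\dots,G_{32}$ of rank $j+H$, which we call its \emph{groups}. Each group contains $32^H$ cells of rank $j$.

Apply Lemma~\ref{lem:half} successively to all windows of ranks $j+1,\dots,j+H$. Each application halves the bound on the load. In a group $G$ we obtain the move
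\[
32^{-H}\sum_{C\subset G}4^{-b_C}\,T_C,\qquad\text{with load at most }2^{3A+3}.
\]
Here $b_C(\xi)$ is the number of irregular windows among the $H$ windows of these ranks that contain $C$. Put $\chi_C=\one\{b_C\le2A\}$. By entrywise comparison, the move
\[
T_G^*=32^{-H}\sum_{C\subset G}\chi_C\,T_C
\]
has load at most $4^{2A}2^{3A+3}=2^{7A+3}$.

Now apply the stochastic matrices $\bar T^*_{G_{32}},\dots,\bar T^*_{G_1}$ one after another, \emph{from the rightmost group to the leftmost}. Their product $\Pi$ is a move in $W$, with load at most
\[
(1+2^{7A+3})^{32}\le2^{256A}\le\Lambda .
\]
A move does not look to the right of its window. Hence the $32$ factors act independently, each as it would on the original configuration. Finally, define
\[
T_W=\tfrac12\,\Pi+\tfrac12\,32^{-H-1}\sum_{C\subset W}T_C .
\]
This move has load at most $\Lambda$, which completes the round.

\medskip\noindent{\bf The resulting change.}
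Let $T^{(s)}$ be the average of the moves in all the cells produced by round $s$. Its load is at most $\Lambda$. For a fixed initial configuration $\xi$, the action of $\bar T^{(s)}$ can be described from the top down.

One of the largest cells is selected uniformly. Within a selected cell $W$, a fair coin decides between two options. The first is to select one subcell uniformly. The second is to pick one subcell $C$ uniformly in each group, and to select it if $\chi_C(\xi)=1$. This continues independently in the selected subcells. In each selected cell of rank $j_0$, one site is selected uniformly.

Let $\mathcal S$ be the set of selected sites, so that $|\mathcal S|\le32^s$. The total decrease of $Q$ is
\[
Z=\sum_{t\in\mathcal S}Z_t .
\]
Here the $Z_t$ are independent of each other and of $\mathcal S$. They have means $g_t$, and by condition \emph{b.} they lie in $[0,1/\delta]$. We write $\mathbf P$ and $\mathbf E$ for this auxiliary randomness.

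Given that $W$ is selected, a subcell $C$ is selected with probability $(\frac12+16\chi_C)\,32^{-H-1}$. Two distinct subcells can both be selected only if they lie in different groups. In that case the probability is
\begin{equation}\label{pair}
\tfrac12\,\chi_C\chi_{C'}\,32^{-2H}\ \le\ 2\,\mathbf P(C\mid W)\,\mathbf P(C'\mid W).
\end{equation}
For a site $t$, let $C_0\supset C_1\supset\dots\supset C_s$ be the cells that contain it, starting from the largest. Put $w_i(t)=\prod_{l=1}^i(\frac12+16\chi_{C_l})$. Then
\begin{equation}\label{select}
\mathbf P(C_i\text{ is selected})=\frac{w_i(t)\,|C_i|}N,\qquad\mathbf P(t\in\mathcal S)=\frac{w_s(t)}N .
\end{equation}

Call a round \emph{spoiled} for $(t,\xi)$ if the factor $\chi_C(\xi)$ defined in that round vanishes for the cell $C$ containing $t$. If at most half of the top $i$ rounds are spoiled, then
\begin{equation}\label{growth}
w_i(t)\ge16^{i/2}\,2^{-i/2}=2^{3i/2}.
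\end{equation}

\medskip\noindent{\bf Few rounds are spoiled.}
Let $t$ be uniform in $[1,N]$, and let $\xi$ be independent of $t$ with law $\mu$. By \eqref{irregular}, the window of rank $j$ containing $t$ is irregular with probability at most $32(1+v_j-v_{j-1})/A$. A spoiled round requires more than $2A$ irregular windows.

Suppose that $r$ rounds are performed, and that $v$ increases by at most $Br(H+1)$ over the ranks involved. Since $H+1\le257A$, we obtain
\begin{equation}\label{spoiled}
\E\,\#\{\text{spoiled rounds}\}\le\frac1{2A}\cdot\frac{32(B+1)\,r(H+1)}A\le\frac{4112\,(B+1)}A\,r .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:charges}, first bound]
Take $A=2^{19}$, so that $H=2^{27}$. Take $j_0=0$ and $r=\lfloor J/(H+1)\rfloor$. For large $J$, \eqref{budget} allows $B=13$, and the right side of \eqref{spoiled} is then at most $r/8$. So the probability that more than half of the rounds are spoiled is at most $1/4$. By condition \emph{c.}, the probability that $g_t<\delta$ is also at most $1/4$. For the move $T=T^{(r)}$, \eqref{select} and \eqref{growth} therefore give
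\[
\E_\mu\mathbf EZ=\frac1N\sum_{t\le N}\E_\mu\big[w_r(t)\,g_t\big]\ \ge\ \frac\delta2\,2^{3r/2}.
\]
On the other hand, by \eqref{dom},
\[
\E_\mu\mathbf EZ=\E_\mu(Q-z)-\E_{\mu\bar T}(Q-z)\ \le\ (2+\Lambda)\,\E_\mu|Q-z| .
\]
Now $2^{3r/2}\ge2^{-3/2}N^{3/(10(H+1))}$, and $3/(10(H+1))>2.2\cdot10^{-9}$. Since $\Lambda$ is an absolute constant, the first bound in \eqref{charges} follows for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charges}, second bound]
Take $A=\lceil2^{21}/\eps\rceil$, and let $I$ be the least integer larger than $320(1+\Lambda)/\eps^2$. Define
\[
r_0=\Big\lfloor\frac{J}{2(H+1)\,22^I}\Big\rfloor,\qquad\beta=\frac1{40(H+1)\,22^I}.
\]
For large $J$ we have $N^\beta\le2^{r_0/2}$. Suppose that the event $\Gamma=\{|Q-z|\le N^\beta\}$ has $\mu(\Gamma)>\eps$. We claim that for each integer $r$ with $r_0\le r\le22^Ir_0$,
\begin{equation}\label{claim}
\mu\big(2^{r/2}\le z-Q<2^{11r}\big)\ \ge\ \frac{\eps^2}{320(1+\Lambda)} .
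\end{equation}
The events in \eqref{claim} with $r=22^ir_0$, $0\le i<I$, are disjoint. So the claim yields a contradiction.

\emph{Choice of the move.} The ranks from $0$ to $J$ contain at least $J/(4r(H+1))$ non-overlapping ranges of length $2r(H+1)$. By \eqref{budget}, $v$ increases by at most $48r(H+1)$ over one of them. Perform $2r$ rounds in that range. By \eqref{spoiled} with $B=24$, the expected number of spoiled rounds is at most $\eps r/8$.

Call $s\le2r$ \emph{unsafe} for $(t,\xi)$ if, for some $i\le s$, more than half of the rounds $s-i+1,\dots,s$ are spoiled. There are at most twice as many unsafe values as spoiled rounds. To see this, take the largest unsafe $s$ together with such a run of rounds, then the largest unsafe value below that run, and so on. The runs obtained are disjoint and cover all unsafe values. Hence there is an $s\in(r,2r]$ that is unsafe with probability at most $\eps/4$. We use the move $T^{(s)}$.

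Call $t$ \emph{good} for $\xi$ if $g_t(\xi)\ge\delta$ and $s$ is not unsafe for $(t,\xi)$. Let $\phi(\xi)$ be the fraction of good sites in $[1,N]$. By condition \emph{c.}, $\E_\mu(1-\phi)\le\eps/2$. Thus $\E_\mu[\phi\,\one_\Gamma]\ge\eps/2$, and so
\begin{equation}\label{goodset}
\mu\big(\Gamma\cap\{\phi\ge\eps/4\}\big)\ge\eps/4 .
\end{equation}

\emph{A second moment.} Fix $\xi$ with $\phi\ge\eps/4$, and put
\[
M=\sum_{t\in\mathcal S,\ t\text{ good}}\frac{Z_t}{g_t\,w_s(t)} .
\]
By \eqref{select}, $\mathbf EM=\phi$. By \eqref{growth}, $w_i(t)\ge2^i$ for all good $t$ and all $i\le s$. In particular $Z\ge\delta2^sM$.

Since $\mathbf EZ_t^2\le g_t/\delta$, the diagonal terms of $\mathbf EM^2$ add up to at most $\delta^{-2}2^{-s}\phi$. This is at most $\phi$ for large $J$.

Two distinct sites $t,t'$ can both be selected only if they have a smallest common cell $C_i$, with $0\le i<s$. By \eqref{pair} and \eqref{select}, such a pair contributes at most
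\[
\frac{2}{N^2\,\mathbf P(C_i\text{ is selected})}=\frac2{N\,w_i(t)\,|C_i|}.
\]
Summing over $t'\in C_i$, over $i$, and over the good $t$ gives at most $4\phi$. Thus $\mathbf EM^2\le5\phi$, and the Paley--Zygmund inequality yields
\[
\mathbf P(M\ge\phi/2)\ge\phi/20\ge\eps/80 .
\]
On this event $\delta\eps2^r/8\le Z\le2^{10r}/\delta$. If also $\xi\in\Gamma$ and $J$ is large, the new configuration lies in the event in \eqref{claim}. By \eqref{goodset}, that event has probability at least $\eps^2/320$ under $\mu\bar T^{(s)}$. Now \eqref{dom} proves the claim.
\end{proof}

\subsection{Optimal alignments as systems of charges}

Fix an integer $\ell$, and let $m=\lfloor n/\ell\rfloor$. Cut $X$ into consecutive blocks $\xi_1,\dots,\xi_m$. All have length $\ell$ except the last, which also takes the remaining letters.

A \emph{skeleton} is a sequence of integers $u=(u_0,\dots,u_m)$ with $0=u_0\le\dots\le u_m=n$. It cuts a word $y$ of length $n$ into the pieces $y_i^u=y_{u_{i-1}+1}\cdots y_{u_i}$. By \eqref{split},
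\begin{equation}\label{skeleton}
\dist(X,Y)=\min_u\sum_{i=1}^m\dist(\xi_i,Y_i^u).
\end{equation}
We call the sum the \emph{cost} of $u$, and denote by $U$ the lexicographically first minimizer.

Condition on $Y=y$ and $U=u$. Let $S_i$ be the set of possible values of the block $\xi_i$, and let $\nu_i$ be its unconditioned law. Define
\[
q_i(\eta)=\dist(\eta,y_i^u),\qquad
\eta'\preceq\eta\iff q_i(\eta)-q_i(\eta')=\dist(\eta,\eta').
\]
The triangle inequality shows that $\preceq$ is a partial order, and $q_i$ is clearly nondecreasing. The conditional law of $X$ is $\mu^u=\nu(\,\cdot\mid K^u)$, where $K^u=\{\xi:U(\xi,y)=u\}$. On $K^u$ we have $Q=\dist(X,y)$.

The set $K^u$ is decreasing. Indeed, passing from $\xi$ to $\zeta\preceq\xi$ lowers the cost of $u$ by exactly $\sum_i\dist(\xi_i,\zeta_i)$. It lowers the cost of any other skeleton by at most this amount. So $u$ remains a minimizer, and no new minimizer appears.

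We thus have a system of charges. Let $\cE^u_t$ be its information field. The next lemma will give condition \emph{a.}

\begin{lem}\label{lem:field}
For every word $y$ of length $n$, every $t<m$ and every real $h$,
\[
\Prob\big(\cE_t^U>h\mid Y=y\big)\le(n+1)\,2^{-h}.
\]
\end{lem}

\begin{proof}
Let $\alpha=(u_0,\dots,u_t)$ be an initial part of a skeleton. Let $O_\alpha$ be the set of $\xi_{\le t}$ for which $\alpha$ is the first minimizer in the comparison of $\xi_1\cdots\xi_t$ with $y_1\cdots y_{u_t}$. For a given value of $u_t$, the sets $O_\alpha$ are disjoint. Hence
\[
\sum_\alpha\nu(O_\alpha)\le n+1 .
\]

If $U$ begins with $\alpha$, then $\xi_{\le t}\in O_\alpha$, and the rest of $U$ is the first minimizer for the remaining parts of the two words. Otherwise one could substitute a cheaper part, or an equally cheap and lexicographically earlier one. In particular $K_t^u\subset O_\alpha$ for every skeleton $u$ beginning with $\alpha$.

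Now fix $\alpha$ and the blocks $\xi_{t+1},\dots,\xi_m$. By the preceding paragraph, there is a single skeleton $u$, not depending on $\xi_{\le t}$, such that $U=u$ whenever $U$ begins with $\alpha$. We may assume that $K^u$ is nonempty. If $\cE^u_t>h$, then by \eqref{field}
\[
\nu(\xi_{\le t})\le2^{-h}\,\nu(K_t^u)\,\mu^u(\xi_{\le t}).
\]
Summing over $\xi_{\le t}$ shows that, given the later blocks, the probability that $U$ begins with $\alpha$ and $\cE_t^U>h$ is at most $2^{-h}\nu(O_\alpha)$. Average over the later blocks and sum over $\alpha$.
\end{proof}

We turn to condition \emph{c.} Call two words \emph{nested} if one is a subsequence of the other.

Suppose that $\xi_i$ and $y_i^u$ are not nested. An optimal alignment between them then contains either a substitution of unequal letters, or both a deletion and an insertion. Perform just that substitution, or just that deletion and that insertion, and let $\sigma$ be the cost incurred. The resulting word $\eta$ has the same length as $\xi_i$. It satisfies $\dist(\xi_i,\eta)\le\sigma$ and $q_i(\eta)\le q_i(\xi_i)-\sigma$. By the triangle inequality both are equalities, so $\eta\preceq\xi_i$. Consequently, for $i<m$,
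\begin{equation}\label{active}
g_i\ \ge\ \min_{a\ne b}c(a,b)\cdot\big(\min_ap_a\big)^\ell\qquad\text{if $\xi_i$ and $y_i^u$ are not nested.}
\end{equation}

\begin{lem}\label{lem:nested}
For each $\rho>0$ there is an $\ell$ such that, with probability tending to one as $n\to\infty$, at most $\rho m$ of the pairs $(\xi_i,Y_i^U)$, $i<m$, are nested.
\end{lem}

\begin{proof}
Let $D(a,b)$ be the expected distance between independent random words of lengths $a$ and $b$. By subadditivity,
\[
\lambda=\lim_n D(n,n)/n=\inf_nD(n,n)/n
\]
exists. Since $D(a+b,a+b)\le D(a,b)+D(b,a)=2D(a,b)$, we have
\begin{equation}\label{support}
D(a,b)\ge\tfrac\lambda2\,(a+b).
\end{equation}

\emph{Step 1: $\lambda/2<(k-1)/(k+1)$.} We build a common subsequence of two infinite random words in i.i.d.\ cycles. In each cycle, read $k+2$ new letters of the first word. Then read new letters of the second word until these $k+2$ letters have appeared in order. Let $\bar a$ and $\bar b$ be the mean numbers of letters read from the two words in a cycle, and let $\bar z$ be the mean number of matches. The mean waiting time for a random letter is $\sum_ap_a/p_a=k$. Hence $\bar a+\bar b=(k+1)\bar z$.

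Now modify the rule, using two distinct letters called $0$ and $1$. If the letters read from the first word are $01^{k+1}$, and the first $k+1$ letters read from the second word are $1^{k+1}$, end the cycle at once with $k+1$ matches. This event has positive probability. On it we lose one match, and save on average $1/p_0+(k+1)/p_1>k+1$ letters. So the modified rule has $\bar a+\bar b<(k+1)\bar z$. The law of large numbers, together with \eqref{sandwich} and \eqref{support}, gives
\[
\frac\lambda2\le1-\frac{2\bar z}{\bar a+\bar b}<\frac{k-1}{k+1}.
\]

Fix $\theta$ with $\lambda/2<\theta<(k-1)/(k+1)$. Call $i<m$ \emph{steep} for $u$ if the length $b=u_i-u_{i-1}$ satisfies $|b-\ell|\ge\theta(b+\ell)$. For $n\ge\ell$ we have $n/2\le\ell m\le n$, and the number of skeletons is at most $\binom{n+m}m\le(9\ell)^m$.

\emph{Step 2: few pairs are nested without being steep.} Fix $u$. If $i$ is not steep, the ratio of the longer length to the shorter one is less than $k'=(1+\theta)/(1-\theta)$, and $k'<k$. In particular the shorter length $a$ is at least $\ell/k$. For the pair to be nested, a sum of $a$ i.i.d.\ positive waiting times of mean $k$ must be less than $k'a$. By Chernoff's bound this has probability at most $e^{-c_1\ell}$, with $c_1>0$ independent of $\ell$.

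For fixed $u$ the pairs are independent. Thus the probability that some skeleton has at least $\rho m/2$ nested pairs that are not steep is at most
\[
(9\ell)^m\,2^m\,e^{-c_1\ell\rho m/2}.
\]

\emph{Step 3: $U$ has few steep indices.} Put $\gamma=(\theta-\lambda/2)\rho/8$. By \eqref{sandwich}, a steep pair has distance at least $\frac\lambda2(b+\ell)+(\theta-\frac\lambda2)\ell$. Using \eqref{support} for the other pairs, a fixed skeleton with at least $\rho m/2$ steep indices has expected cost at least $(\lambda+2\gamma)n$.

The cost is a function of $2n$ independent letters, and changing one letter changes it by at most $2$. By the bounded differences inequality \cite{Mc}, such a function deviates from its mean by $x$ in a given direction with probability at most $e^{-x^2/(4n)}$. So the probability that some skeleton with at least $\rho m/2$ steep indices costs at most $(\lambda+\gamma)n$ is at most
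\[
(9\ell)^m\,e^{-\gamma^2\ell m/4}.
\]
The same inequality shows that the cost of $U$, which is $\dist(X,Y)$, is at most $(\lambda+\gamma)n$ with probability tending to one.

For a sufficiently large fixed $\ell$, the bounds displayed in Steps 2 and 3 both tend to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
Let $\eps\in(0,1]$, and choose $\ell$ by Lemma~\ref{lem:nested} with $\rho=\eps/256$. Let $N=32^J$ be the largest power of $32$ that is less than $m$. Then $N\ge m/32\ge n/(64\ell)$. Let $\delta$ be the smaller of $1/(2\ell)$ and the right side of \eqref{active}. We check that the system associated with $(Y,U)$ satisfies the hypotheses of Theorem~\ref{thm:charges} with probability tending to one.

Put $V^*=\max_{t\le N}\cE_t^U$. By Lemma~\ref{lem:field},
\[
\E(V^*-11J)_+\le2N(n+1)\,2^{-11J}\le130\,\ell\,2^{-J}\longrightarrow0 .
\]
Hence $\E[V^*\mid Y,U]\le12J$ with probability tending to one. This is condition \emph{a.}

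Condition \emph{b.} always holds, because two words of length $\ell$ are at distance at most $2\ell$.

By Lemma~\ref{lem:nested} and \eqref{active}, with probability tending to one at most $\rho m\le\eps N/8$ of the sites $i\le N$ have $g_i<\delta$. By Markov's inequality, with probability tending to one the conditional probability of the opposite event, given $(Y,U)$, is at most $\eps/8$. Condition \emph{c.} then holds.

Thus, with probability tending to one, the conditional law of $\dist(X,Y)$ given $(Y,U)$ obeys both bounds in \eqref{charges}, for every $z$. Averaging over $(Y,U)$ gives, for large $n$ and all $z$,
\[
\E|\dist(X,Y)-z|\ge\tfrac12N^{2\kappa}\ge2n^\kappa,\qquad
\Prob\big(|\dist(X,Y)-z|\le2n^{\beta/2}\big)\le2\eps .
\]
Since $\eps$ is arbitrary and $\beta$ depends only on $\eps$, this proves the theorem for $\dist(X,Y)$. For $L(X,Y)$, take $c=2$ off the diagonal, so that $\dist(X,Y)=2n-2L(X,Y)$.
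\end{proof}

\section{Extensions}

\subsection{Similarity scores}

In applications an alignment is often given a score $s_+$ for each match, a score $s_-<s_+$ for each mismatch, and a penalty $g$ for each unpaired letter, with $g+s_+/2>0$. For two words of length $n$, the optimal score equals $s_+n-(g+s_+/2)\,\dist(X,Y)$. Here $\dist$ is the edit distance with
\[
c(a,b)=\min\Big\{2,\ \frac{s_+-s_-}{g+s_+/2}\Big\}\qquad(a\ne b).
\]
Theorem~\ref{thm:words} therefore gives power-law fluctuations for all these scores.

\subsection{Comparison with a fixed word}

Only the letters of $X$ are changed in the proof, and Lemma~\ref{lem:field} holds for every word $y$. The randomness of $Y$ enters only through Lemma~\ref{lem:nested}. In the last step of the proof one may therefore average over $U$ alone. It follows that \eqref{main1} and \eqref{main2} hold for $L(X,y)$ and $\dist(X,y)$, for all words $y$ outside a set whose probability tends to zero. The randomness of one of the two words is already enough to produce power-law fluctuations.

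\end{document}
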